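\documentclass[oneside,12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsthm,amssymb,amsmath,amsfonts}
\usepackage{hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H^{n-1}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Brakke regularity for a free boundary phase transition]{Brakke regularity for a parabolic free boundary phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Brakke-type regularity theorem for the parabolic \textit{free boundary Allen--Cahn equation}
\[
\partial_tu=\Delta u\ \text{ in }\{|u|<1\},\qquad |\nabla u|=1/\eps\ \text{ on }\partial\{|u|<1\}.
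\]
If the interface of a viscosity solution is flat, separates the two phases, and has density ratios bounded by a constant less than three, then it is smooth, with estimates of all orders independent of $\eps$. The number three is optimal. For classical solutions, uniform estimates also follow from a density ratio close to one, or from a curvature bound on the free boundary of a thin interface. In particular, the interior estimate of An-Lacroix and Tashiro needs neither a lower bound on the gradient nor a bound on the velocity. We also compute the first two terms of the error in the mean curvature flow equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Allen--Cahn energy
\begin{equation}\label{eq:energy}
\int\left(\frac\eps2|\nabla u|^2+\frac{W(u)}\eps\right)dx,
\end{equation}
where $W$ is a double-well potential, approximates the area of an interface by a layer of thickness $\eps$. A central problem is to decide when this layer is regular uniformly in $\eps$. In the elliptic case, this was done for Lipschitz layers by Caffarelli and C\'ordoba \cite{CC}, for flat minimizers by Savin \cite{Sav}, and for critical points of density close to one by K.~Wang \cite{KW}.

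\subsection{Parabolic Allen--Cahn equation and Brakke's theorem}
Brakke's theorem \cite{Bra} says that a weak mean curvature flow close to a plane of multiplicity one is smooth. See \cite{Whi,KT,ST,DGS} for other versions and proofs. For smooth $W$, Ilmanen \cite{Ilm} proved that the gradient flow of \eqref{eq:energy} converges to a Brakke flow. Nguyen and Wang \cite{NW} obtained a diffuse form of Brakke's theorem for this equation. They assume non-positive discrepancy and an energy ratio close to one, and their conclusion is a $C^{2,\alpha}$ estimate for the intermediate level surfaces.

\subsection{Parabolic free boundary Allen--Cahn equation}
The choice $W=\frac12\chi_{(-1,1)}$ leads to
\begin{equation}\label{eq:FBAC}
\left\{\begin{alignedat}{2}
\partial_tu&=\Delta u\quad&&\text{in}\quad\{|u|<1\},\\
|\nabla u|&=1/\eps\quad&&\text{on}\quad\partial\{|u|<1\}.
\end{alignedat}\right.
\end{equation}
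In the stationary case, flat minimizers were studied by Valdinoci \cite{Val}, and uniform second-order estimates are due to An \cite{An}. For fixed $\eps$, each free boundary is that of a one-phase parabolic Bernoulli problem, for which Andersson and Weiss \cite{AW} proved a flatness theorem. Such a theorem applies to \eqref{eq:FBAC} only at scales of order $\eps$ or smaller.

The closest earlier result is due to An-Lacroix and Tashiro \cite{AT}. Let $\nu=\nabla u/|\nabla u|$ and $\mathbf B=\nabla\nu$. Let $\mathbf A=\mathbf B(I-\nu\otimes\nu)$, $H=\operatorname{tr}\mathbf A$ and $v=-\partial_tu/|\nabla u|$ be the second fundamental form, mean curvature and normal velocity of the level surfaces. They consider classical solutions satisfying
\begin{equation}\label{eq:AT}
\eps|\nabla u|\ge\tfrac12,\qquad|\mathbf B|\le\eta,\qquad|v|\le\eta,\qquad\eps\eta\ll1
\end{equation}
throughout the interface, and prove uniform $C^\alpha$ bounds for $\mathbf B$ and $v$, together with $|v+H|\le C\eps\eta^2$. They raise the problem of a Brakke-type theorem for Allen--Cahn equations. We prove such a theorem for \eqref{eq:FBAC}, so that bounds like \eqref{eq:AT} become conclusions.

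\subsection{Main results}
Throughout, $n\ge2$, $x=(x',x_n)$, $Q_r=B_r\times(-r^2,0]$ and $\mathcal I_r=\{|u|<1\}\cap Q_r$. We denote by $\Gamma^\pm$ the part of the free boundary where $u=\pm1$. Set
\[
\mu_t:=\frac{\eps^2|\nabla u|^2+1}{4\eps}\,\chi_{\{|u(\cdot,t)|<1\}}\,dx,\qquad
\rho_r(x):=\frac{e^{-|x|^2/4r^2}}{(4\pi r^2)^{(n-1)/2}}.
\]
With this normalization, the planar solution $\max\{-1,\min\{1,x_n/\eps\}\}$ has unit energy per unit area. The \textit{density ratio} is
\[
\Theta(u;Q_R):=\sup\left\{\int_{B_R}\rho_r(x-y)\,d\mu_t(x):(y,t)\in Q_R,\ \eps\le r\le R\right\},
\]
and likewise for other centers. Viscosity and classical solutions are defined in Section~\ref{sec:prelim}.

\begin{theorem}[Flatness implies regularity]\label{thm:flat}
For $\lambda\in(0,1)$ there is $\delta_0=\delta_0(n,\lambda)>0$ such that the following holds. Let $0<\eps\le\delta\le\delta_0$, and let $u$ be a viscosity solution of \eqref{eq:FBAC} in $Q_1$ with
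\begin{equation}\label{eq:flat}
u=\pm1\quad\text{in }Q_1\cap\{\pm x_n\ge\delta\}.
\end{equation}
Assume any one of the following.
\begin{itemize}
\item[(a)] $\Theta(u;Q_1)\le3-\lambda$.
\item[(b)] There is a level $\bar u$, $|\bar u|\le1-\lambda$, such that for every $t$ each line parallel to $e_n$ meets $\{u(\cdot,t)=\bar u\}$ at most once.
\item[(c)] $u$ is classical, and at every time each of $\Gamma^+$ and $\Gamma^-$ lies in the graph of a $1$-Lipschitz function of $x'$.
\item[(d)] $u$ is classical and $\mu_t(B_1)\le(3-\lambda)\omega_{n-1}$ for every $t$.
\end{itemize}
Then $u$ is classical in $Q_{1/2}$, and for all $k,m\ge0$,
\begin{equation}\label{eq:main}
|\nabla^k\partial_t^m(\eps u-x_n)|\le C(n,\lambda,k,m)\,\delta\quad\text{in }\mathcal I_{1/2}.
\end{equation}
\end{theorem}

The estimate holds up to the free boundary and up to the final time. No sign is assumed for the discrepancy, and in case (b) no energy bound is assumed. The next theorem replaces \eqref{eq:AT} by two conditions on the shape of the sets $\{|u(\cdot,t)|<1\}$.

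\begin{theorem}[Interior parabolic estimate]\label{thm:curv}
There is $\delta_1=\delta_1(n)>0$ such that the following holds. Let $0<\eps\le1\le\eta$, and let $u$ be a classical solution of \eqref{eq:FBAC} in $Q_1$ such that
\begin{itemize}
\item[(i)] $|\mathbf A|\le\eta$ on the free boundary;
\item[(ii)] no slice $\{|u(\cdot,t)|<1\}$ contains a ball of radius $\delta_1/\eta$.
\end{itemize}
Then in $\mathcal I_{1/2}$, for all $k+m\ge1$,
\begin{gather}
|\nabla^k\partial_t^m(\eps u)|\le C(n,k,m)\,\eta^{k+2m-1},\qquad\bigl|\eps|\nabla u|-1\bigr|\le C(n)\eps^2\eta^2,\label{eq:reg}\\
\left|v+H+\eps u|\mathbf A|^2+\frac{\eps^2}3(1+3u^2)\operatorname{tr}\mathbf A^3\right|\le C(n)\eps^3\eta^4.\label{eq:law}
\end{gather}
Moreover, $\eps\eta\le1$ unless $\mathcal I_{1/2}$ is empty.
\end{theorem}

When the density is close to one, no geometric hypothesis is needed.

\begin{theorem}[Brakke-type regularity]\label{thm:brakke}
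There is $\delta_2=\delta_2(n)>0$ such that every classical solution of \eqref{eq:FBAC} in $Q_1$ with $\eps\le\delta_2$ and $\Theta(u;Q_1)\le1+\delta_2$ satisfies \eqref{eq:reg} and \eqref{eq:law} in $\mathcal I_{1/2}$ with $\eta=1$.
\end{theorem}

\begin{remark}[Comparison with the earlier estimate]
The hypotheses \eqref{eq:AT} imply (i) and (ii): following a gradient line shows that a ball in which $\eps|\nabla u|\ge\frac12$ has radius at most $2\eps$. The H\"older estimates of \cite{AT} follow, on each local sheet of the interface, from \eqref{eq:reg} and \eqref{eq:law} by interpolation. By \eqref{eq:law}, their rate $\eps$ is exact where $u\mathbf A$ stays away from zero, and it improves to $\eps^2$ on $\{u=0\}$.
\end{remark}

\begin{remark}[Optimality]
Three parallel planar layers satisfy \eqref{eq:flat} with $\delta=5\eps$, and satisfy (a) and (d) with $\lambda=0$. They violate \eqref{eq:main}, so the threshold three is optimal. It exceeds the threshold two of \cite{KT} because \eqref{eq:flat} forces an odd number of layers. Hypothesis (ii) cannot be dropped: the traveling wave $u=-\min\{1,e^{-x_n/\eps+t/\eps^2}\}$ has $\mathbf B=0$ and $v=1/\eps$.
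\end{remark}

\begin{remark}[Smooth limits and ancient solutions]
Let $u_j$ be classical solutions with $\eps_j\to0$, and suppose that $\mu^j_t\,dt$ converges weakly to the area measure of a smooth embedded mean curvature flow. By \eqref{eq:average} below, Theorem~\ref{thm:brakke} applies in cylinders of a size independent of $j$. Hence all derivatives of $\eps_ju_j$ are locally bounded in the interface, uniformly in $j$. Applying the theorem at large scales shows that a classical ancient solution with $\Theta(u;Q_R)\le1+\delta_2$ for all $R$ is planar or identically $\pm1$.
\end{remark}

We use $s=\eps u$ as a coordinate. The height of the level surfaces is then a multivalued solution of a quasilinear Neumann problem on a strip of width $2\eps$. A multivalued hodograph transform was used for the Stefan problem in \cite{DFS}, and our improvement of flatness follows the compactness scheme of Savin \cite{Sav} and De Silva \cite{DS}. The idea of playing contact sets from above and below against an energy bound is also Savin's. For parabolic contact sets, see \cite{Tso,YW}. The main step here is a measure estimate on the collapsing strip, with asymptotically sharp constant. It shows that if the highest and lowest branches separate, then almost every vertical line crosses almost every level three times. We do not treat the other potentials discussed in \cite{AT}.

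Section~\ref{sec:prelim} sets up the hodograph transform, and Section~\ref{sec:measure} proves the measure estimate. Sections~\ref{sec:flat} and \ref{sec:higher} prove Theorem~\ref{thm:flat} in cases (a)--(c) and derive the law of motion. Section~\ref{sec:mono} contains the monotonicity formula and case (d). Theorems~\ref{thm:curv} and \ref{thm:brakke} are proved in Section~\ref{sec:proofs}. Appendix~\ref{sec:app} contains the linear estimates.

\begin{center}
\begin{tabular}{p{2.6cm}p{11cm}}
\multicolumn{2}{c}{\textbf{Notation}}\\[0.5em]
$U$ & $\eps u$\\
$\Omega$, $\Sigma$, $\Gamma$ & $\{|u|<1\}$, its relative closure, and $\Sigma\setminus\Omega=\Gamma^+\cup\Gamma^-$\\
$\Omega_t$, $\Gamma_t$ & time slices\\
$B_r'$, $Q_r'$, $\nabla'$ & ball, backward cylinder and gradient in $x'$; $\omega_{n-1}=|B'_1|$\\
$Z=(x',s,t)$ & a point of the strip $\{|s|\le\eps\}$, whose \textit{faces} are $\{s=\pm\eps\}$\\
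$S_r(Z_0)$ & $\{(x',t)\in Q'_r(x_0',t_0),\ |s-s_0|<r,\ |s|\le\eps\}$\\
$C^{k+\alpha}$ & parabolic H\"older space
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:prelim}

\subsection{Classical and viscosity solutions}
Let $u$ be continuous with values in $[-1,1]$, and caloric in $\Omega$. We call $u$ a \textit{classical solution} if near each point of $\Gamma$, after a rotation of space, $\Omega=\{x_n>f(x',t)\}$ with $f$ smooth, $u$ is smooth in $\Sigma$, and $|\nabla U|=1$ on $\Gamma$.

We call $u$ a \textit{viscosity solution} (compare \cite{Kim,DS}) if the following holds for all $(x_0,t_0)\in\Gamma^\pm$, all small $r$, and all smooth $\psi$ with $\psi(x_0,t_0)=0$ and $\nabla\psi(x_0,t_0)\ne0$.
\begin{itemize}
\item[(V1)] If $\eps\mp U\le\psi$ in $\Sigma\cap Q_r(x_0,t_0)$, then $|\nabla\psi(x_0,t_0)|\ge1$.
\item[(V2)] If $\eps\mp U\ge\psi$ in $Q_r(x_0,t_0)$, then $|\nabla\psi(x_0,t_0)|\le1$.
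\end{itemize}
Classical solutions are viscosity solutions. The rescaling $u(x_0+rx,t_0+r^2t)$ replaces $\eps$ by $\eps/r$ and preserves $\Theta$. Restriction to a subcylinder does not increase $\Theta$.

Let $u$ be classical and $e=|\nabla U|^2+1$. For functions $\varphi$ and vector fields $\xi$ compactly supported in space,
\begin{gather}
\frac d{dt}\int_{\Omega_t}\varphi e=\int_{\Omega_t}\varphi_te-2\varphi U_t^2-2U_t\nabla\varphi\cdot\nabla U,\label{eq:dissip}\\
\int_{\Omega_t}e\operatorname{div}\xi-2D\xi(\nabla U,\nabla U)=2\int_{\Omega_t}U_t\,\xi\cdot\nabla U.\label{eq:stress}
\end{gather}
These follow by integration by parts, as in the one-phase problem \cite{Wei}. The boundary terms cancel because, on $\Gamma^\pm$, we have $e=2$, the outer normal is $\pm\nabla U$, and the outward velocity is $\mp U_t$. In the sense of distributions,
\begin{equation}\label{eq:flux}
(\partial_t-\Delta)(\eps^2-U^2)=2|\nabla U|^2\chi_\Omega-2\eps\,\Hn\llcorner\Gamma_t.
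\end{equation}

\subsection{The hodograph transform}
Near a point of $\Omega$ where $\partial_nU>0$, we can write $x_n=U+z(x',U,t)$. If $p=(p',p_n)=(\nabla'z,z_s)$, then $\nabla U=(-p',1)/(1+p_n)$. Applying $\partial_t-\Delta$ to the identity for $x_n$ gives
\begin{equation}\label{eq:hod}
z_t=a(\nabla z):D^2z:=\Delta'z-\frac{2\nabla'z\cdot\nabla'z_s}{1+z_s}+\frac{1+|\nabla'z|^2}{(1+z_s)^2}\,z_{ss}.
\end{equation}
The condition $|\nabla U|=1$ becomes
\begin{equation}\label{eq:bc}
z_s=b(\nabla'z),\qquad b(p'):=\sqrt{1+|p'|^2}-1.
\end{equation}
Note that $a(0)=I$, $b(0)=0$ and $Db(0)=0$. We call an affine function $\ell=c+p'\cdot x'+b(p')s$ \textit{planar}.

Now let $u$ be a viscosity solution for $(x',t)$ in a cylinder and $x_n$ in an open interval, with $u=1$ near the upper end of that interval. Define
\[
z^+(x',s,t):=\sup\{x_n-s:(x,t)\in\Sigma,\ U(x,t)=s\},\qquad|s|\le\eps,
\]
with $\sup\emptyset=-\infty$. The height $s+z^+$ is upper semicontinuous after truncation from below at any point of the interval. If $u=-1$ near the lower end, we define $z^-$ by the infimum, and both functions are then finite. The symmetry $u\mapsto-u(x',-x_n,t)$ exchanges their roles.

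A point $Z$ with $|s|<\eps$ is \textit{regular} for $z^+$ if $z^+(Z)$ is finite and $\partial_nU(x',s+z^+(Z),t)>0$. By the implicit function theorem and upper semicontinuity, $z^+$ is a smooth solution of \eqref{eq:hod} near a regular point.

\begin{lemma}[Touching]\label{lem:touch}
Let $\varphi$ be smooth, $\varphi\ge z^+$ in $S_r(Z_0)$ and $\varphi(Z_0)=z^+(Z_0)$. Suppose that $p=\nabla\varphi(Z_0)$ satisfies $|p|<1$. If $|s_0|<\eps$, then $Z_0$ is regular. If $s_0=\pm\eps$, then $\pm(p_n-b(p'))\le0$.
\end{lemma}

\begin{proof}
Let $x_0=(x_0',s_0+z^+(Z_0))$. Define $V$ near $(x_0,t_0)$ by $x_n=V+\varphi(x',V,t)$, so that $\nabla V(x_0,t_0)=(-p',1)/(1+p_n)$. At nearby points of $\Sigma$ with $t\le t_0$ we have $x_n\le U+\varphi(x',U,t)$, that is, $U\ge V$. Equality holds at $(x_0,t_0)$.

If $|s_0|<\eps$, then $\nabla U=\nabla V$ there, so $Z_0$ is regular. If $s_0=\eps$, then (V1) gives $|\nabla V|\ge1$, which means $p_n\le b(p')$. Let $s_0=-\eps$. Every point with $U=-\eps$ lies at or vertically below a point of $\Gamma^-$. Hence $U\ge V$ in a full backward neighborhood, and (V2) gives $p_n\ge b(p')$.
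\end{proof}

We apply the lemma to normalized functions. Given planar $\ell_j$ with $\nabla'\ell_j\to0$ and positive numbers $h_j\to0$, set
\begin{equation}\label{eq:w}
w_j^\pm:=\frac{z_j^\pm-\ell_j}{h_j},\qquad\beta_j(q):=\frac{b(\nabla'\ell_j+h_jq)-b(\nabla'\ell_j)}{h_j}.
\end{equation}
Then $\beta_j\to0$ in $C^\infty_{\rm loc}$. Suppose that functions $\varphi_j$ with uniformly bounded gradients touch $w_j^+$ from above. For large $j$, either the contact point is regular and
\begin{equation}\label{eq:inner}
\partial_tw_j^+=a_j:D^2w_j^+\quad\text{there, with }a_j=I+o(1),
\end{equation}
or it lies on the face $s=\pm\eps_j$ and
\begin{equation}\label{eq:face}
\pm\bigl(\partial_s\varphi_j-\beta_j(\nabla'\varphi_j)\bigr)\le0.
\end{equation}

\begin{lemma}[Estimate away from the faces]\label{lem:interior}
There is $\kappa_0(n)>0$ with the following property. Let $|s_0|+d<\eps$, and let $|z^\pm-\ell|\le\kappa d$ in $\overline{S_d(Z_0)}$, where $\ell$ is planar and $\kappa,|\nabla'\ell|\le\kappa_0$. Then in $S_{d/4}(Z_0)$, $z^+=z^-$ is a smooth solution of \eqref{eq:hod}, and
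\[
|\nabla^k\partial_t^m(z^\pm-\ell)|\le C(n,k,m)\,\kappa\,d^{1-k-2m}.
\]
\end{lemma}

\begin{proof}
Let $x_0=(x_0',s_0+\ell(Z_0))$. If $U\ge s_0+d$ at a point of $Q_{d/2}(x_0,t_0)$, then the value $s_0+d$ is taken at or vertically below that point. This contradicts the bound on $z^-$. Similarly, $U>s_0-d$ in this cylinder. Hence $F=x_n-U-\ell(x',U)$ is caloric there, and $|F|\le\kappa d$.

Interior estimates bound the derivatives of $F$ and give $\partial_nU\ge\frac12$ in $Q_{2d/5}(x_0,t_0)$. This cylinder contains all the points $(x',s+z^\pm(Z),t)$ with $Z\in S_{d/4}(Z_0)$. So $z^+=z^-$, and the estimates follow by differentiating $z-\ell=F(x',s+z,t)$.
\end{proof}

\section{The measure estimate}\label{sec:measure}

In this section, $u_j$ are viscosity solutions in $\mathcal C:=B_1'\times(-1,1)\times(-1,0]$ with $\eps_j\to0$, and $u_j=1$ for $x_n\ge\frac12$. We use the notation \eqref{eq:w}, with $\ell_j\to0$ and $h_j\to0$.

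\begin{proposition}[Measure estimate]\label{prop:measure}
Suppose that $\sup w_j^+\le o(1)$ and that $w_j^+(Z_j)\to0$ for some $Z_j\to0$. Fix $\kappa>0$, and let $G_j^+$ be the set of regular points at which $|w_j^+|\le\kappa$ and $|\nabla w_j^+|\le1$. Then
\[
\frac{|G_j^+|}{2\eps_j|Q_1'|}\longrightarrow1.
\]
\end{proposition}

\begin{proof}
\noindent\textit{Step 1. The upper limit vanishes.}
Along any subsequence, let $\overline w(x',t)$ be the upper half-relaxed limit of $\max\{w_j^+,-1\}$. We claim that $\overline w$ is a viscosity subsolution of the heat equation in $Q_1'$.

Let $\psi(x',t)$ touch $\overline w$ strictly from above. If $\overline w=-1$ at the contact point, then $\psi$ has a minimum there, and there is nothing to prove. Otherwise, fix $\gamma>0$ and put
\[
\varphi_j=\psi+s\beta_j(\nabla'\psi)+\gamma s^2.
\]
Along a subsequence, $w_j^+-\varphi_j$ has local maxima converging to the contact point. Since $D\beta_j\to0$,
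\[
\partial_s\varphi_j-\beta_j(\nabla'\varphi_j)=2\gamma s+o(\eps_j).
\]
By \eqref{eq:face}, the maxima are not on the faces. Then \eqref{eq:inner} gives $\psi_t\le\Delta'\psi+2\gamma$ in the limit, which proves the claim.

Since $\overline w\le0=\overline w(0,0)$, the strong maximum principle gives $\overline w\equiv0$. The subsequence was arbitrary. Hence, for each $\gamma>0$, the projection of $\{w_j^+\ge-\gamma^2/4\}$ is $o(1)$-dense in compact subsets of $Q_1'$.

\medskip
\noindent\textit{Step 2. Sliding paraboloids.}
Fix a compact set $E\subset B_1'\times(-1,0)$ and a small $\gamma>0$. Write $X=(x',s)$ and $Y=(y',\sigma)$. For $(y',\tau)\in E$ and $|\sigma|\le(1-\gamma)\eps_j$, let
\[
P(X,Y)=\tfrac12|X-Y|^2+s\beta_j(x'-y'),\qquad\varphi(X,t)=P(X,Y)+\tau-t.
\]
We work in the box $|x'-y'|\le2\gamma$, $|t-\tau|\le\gamma^2$, $|s|\le\eps_j$, and take $j$ large, uniformly in $(Y,\tau)$. If $t=\tau-\gamma^2$ or $|x'-y'|=2\gamma$, then $\varphi\ge\gamma^2-o(1)>w_j^+$. By Step 1, $w_j^+>\varphi$ at some point with $(x',t)$ close to $(y',\tau+\gamma^2/2)$.

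Thus there is a first time at which $M:=\max_X(w_j^+-\varphi)\ge0$, and at that time $\varphi+M$ touches $w_j^+$ from above. We have
\[
\varphi_s-\beta_j(\nabla'\varphi)=s-\sigma+o(\eps_j),
\]
so \eqref{eq:face} excludes both faces. The contact point is therefore regular. In particular $w_j^+$ is continuous there, which forces $M=0$. At this point $|w_j^+|\le3\gamma^2+o(1)$ and $|\nabla w_j^+|\le2\gamma+o(1)$, so it belongs to $G_j^+$.

\medskip
\noindent\textit{Step 3. The Jacobian.}
Write $w=w_j^+$. The contact point determines $(Y,\tau)$ through
\[
\nabla_XP(X,Y)=\nabla w(X,t),\qquad\tau=t+w(X,t)-P(X,Y).
\]
Since $P_{XY}=-I+o(1)$, these equations define a smooth map $(X,t)\mapsto(Y,\tau)$ near $G_j^+$. Put $N=P_{XX}-D^2w$. Then $P_{XY}D_XY=-N$ and $d\tau=(1+w_t)\,dt-P_Y\cdot dY$. So the Jacobian is
\[
J=(1+o(1))\,|1+w_t|\,|\det N|.
\]
At a contact point, $N\ge0$ and $1+w_t\ge0$. Moreover, \eqref{eq:inner} gives
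\[
(1+w_t)+\operatorname{tr}(a_jN)=1+\operatorname{tr}(a_jP_{XX})=n+1+o(1).
\]
The arithmetic--geometric mean inequality for $1+w_t$ and the $n$ eigenvalues of $a_jN$ yields $J\le1+o(1)$. By the area formula,
\[
2(1-\gamma)\eps_j|E|\le(1+o(1))|G_j^+|.
\]
We conclude by letting $\gamma\to0$ and letting $E$ exhaust the cylinder.
\end{proof}

Crossings cost energy, because $\mu_t\ge\frac1{2\eps}|\partial_nU|\chi_{\Omega_t}dx$. Suppose that, for all $(x',s,t)$ outside a set of measure $o(\eps_j)$, the equation $U_j(x',x_n,t)=s$ has at least $L$ solutions with $|x_n|\le o(1)$. The one-dimensional area formula then gives, for each fixed $r>0$,
\begin{equation}\label{eq:count}
\liminf_{j\to\infty}\iint_{\mathcal C}\rho_r\,d\mu_t^j\,dt\ge L\int_{B_1'}\rho_r(x',0)\,dx'.
\end{equation}
The right-hand side tends to $L$ as $r\to0$.

\begin{corollary}\label{cor:one}
Suppose that $(0,0)\in\Sigma_j$ and that $u_j=1$ on $\{x_n\ge\kappa_j\}$, where $\kappa_j\to0$. Then \eqref{eq:count} holds with $L=1$. If also $u_j=1$ on $\{x_n\le-\kappa_j\}$, then it holds with $L=2$.
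\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:measure} with $\ell_j=0$ and $h_j=(\kappa_j+\eps_j)^{1/2}$. Each point of $G_j^+$ gives a crossing with $\partial_nU_j>0$. In the second case there must be another crossing below it, above the height $-\kappa_j$.
\end{proof}

\section{Improvement of flatness}\label{sec:flat}

In this section and the next, $u$ satisfies \eqref{eq:flat} with $\eps\le\delta\le\frac1{100}$, and one of (a), (b), (c). We restrict $u$ to $(x',t)\in Q'_{7/8}$ and extend it by $\pm1$ to all $x_n\in\R$. Then $|z^\pm|\le2\delta$.

\begin{proposition}[Improvement of flatness]\label{prop:improve}
There are $\theta(n)\in(0,\frac12)$, $C(n)$ and $h_0(n,\lambda)>0$ with the following property. Let $Z_0$ lie on a face, with $(x_0',t_0)\in Q'_{3/4}$, and let $r\le\frac18$. Suppose that
\[
|z^\pm-\ell|\le hr\quad\text{in }S_r(Z_0),
\]
where $\ell$ is planar and $h,|\nabla'\ell|\le h_0$. Then there is a planar $\tilde\ell$ such that
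\[
|z^\pm-\tilde\ell|\le\tfrac12h\theta r\quad\text{in }S_{\theta r}(Z_0),\qquad|\nabla'\tilde\ell-\nabla'\ell|\le Ch.
\]
\end{proposition}

No relation between $r$, $h$ and $\eps$ is required.

\begin{proof}
The constants $\theta$ and $C$ are fixed in Step 3. Suppose that there are counterexamples with $h_j\to0$ and $\nabla'\ell_j\to0$, all satisfying the same one of (a), (b), (c). After rescaling, translating and using the symmetry, we have $r=1$, $Z_0=(0,-\eps_j,0)$ and $\ell_j(0)=0$. We may assume that $\eps_j\to\eps_\infty\in[0,\infty]$.

We use the variable $\sigma=s+\eps_j$, whose limiting range is $I=[0,2\eps_\infty]\cap[0,1)$. Let $\overline w$ be the upper half-relaxed limit of $w_j^+$, and $\underline w$ the lower one of $w_j^-$. Then $-1\le\underline w\le\overline w\le1$. We pass to a subsequence along which the closed graphs of $w_j^\pm$ converge as sets. Each value of $\overline w$ or $\underline w$ is then a limit along the whole sequence. We first show that $\overline w=\underline w$.

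\medskip
\noindent\textit{Step 1. The case $\eps_\infty>0$.}
Extend $\overline w$ and $\underline w$ to $|\sigma|<1$ by repeated even reflection. We claim that $\overline w$ is a subsolution of the heat equation. Away from the planes of reflection, this follows from \eqref{eq:inner}.

Let $\psi$ touch $\overline w$ strictly from above at a point of $\{\sigma=0\}$. By averaging, we may take $\psi$ even in $\sigma$. For small $\gamma>0$ and large $j$, \eqref{eq:face} shows that the nearby maximum of $w_j^+-(\psi-\gamma\sigma)$ is not on the face. Using \eqref{eq:inner}, and letting $j\to\infty$ and then $\gamma\to0$, we get $\psi_t\le\Delta\psi$. The other face is treated in the same way. By symmetry, $\underline w$ is a supersolution.

By Lemma~\ref{lem:interior}, $w_j^+=w_j^-$ is equicontinuous on compact sets away from the faces. Hence $\overline w=\underline w$ off the planes of reflection. The non-negative subsolution $\overline w-\underline w$ vanishes almost everywhere, so it vanishes identically by the mean value inequality.

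\medskip
\noindent\textit{Step 2. The case $\eps_\infty=0$.}
By the argument in Step 1 of Proposition~\ref{prop:measure}, $\overline w$ is a subsolution and $\underline w$ a supersolution of the heat equation in $Q_1'$. Suppose that $\overline w-\underline w=3\gamma>0$ at some point $(x_*',t_*)$. Choose points $Z_j^\pm$ converging to it along which $w_j^\pm$ tend to these two values. Choose $r_j\to0$ so slowly that
\[
\eps_j+h_j+|x_j'^\pm-x_*'|+|t_j^+-t_j^-|^{1/2}=o(r_j).
\]
Rescale by $r_j$ around the point $(x_*',\ell_j(x_*',0))$ and the time $\max\{t_j^+,t_j^-\}$, keeping the same notation. The values of $w_j^\pm$ do not change, we still have $\eps_j,h_j\to0$, and $\Sigma_j\subset\{|x_n|\le o(1)\}$ over $Q_1'$.

By the definition of the relaxed limits, Proposition~\ref{prop:measure} applies to $w_j^+-\overline w(x_*',t_*)$. By symmetry, it also applies to $w_j^--\underline w(x_*',t_*)$. Taking $\kappa=\gamma$, we obtain sets $G_j^\pm$ whose complements have measure $o(\eps_j)$, with
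\begin{equation}\label{eq:gap}
\inf_{G_j^+}w_j^+-\sup_{G_j^-}w_j^-\ge\gamma.
\end{equation}
For $(x',s,t)\in G_j^+\cap G_j^-$, the function $U_j(x',\cdot,t)$ crosses the level $s$ at two distinct points, with slope $1+o(1)$ at both. It must therefore take the value $s$ a third time between them. We show that this is impossible in each case.

In case (a), \eqref{eq:count} with $L=3$ and a small fixed $r$ contradicts $\Theta\le3-\lambda$.

In case (b), suppose first that $h_j/\eps_j\to0$. Then Lemma~\ref{lem:interior} gives $w_j^+=w_j^-$ for $(x',t)\in Q'_{1/2}$ and $|s|<\eps_j/8$, contrary to \eqref{eq:gap}. So we may assume that $h_j\ge c\eps_j$ for some $c>0$. Since $|\bar u_j|\le1-\lambda$, Fubini's theorem provides $(x',s_1,t)\in G_j^+$ and $(x',s_2,t)\in G_j^-$ with
\[
s_1<\eps_j\bar u_j<s_2,\qquad s_2-s_1\le c\gamma\eps_j/4.
\]
By \eqref{eq:gap}, the highest crossing of $s_1$ lies at least $\gamma h_j-2(s_2-s_1)>0$ above the lowest crossing of $s_2$. Going up this line, $U_j$ takes the values $-\eps_j,s_2,s_1,\eps_j$ in this order. It crosses $\eps_j\bar u_j$ three times, contrary to (b).

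In case (c), test \eqref{eq:flux} with a fixed nonzero cutoff $\zeta(x',t)\ge0$. The area formula gives
\[
\int|\nabla U_j|^2dx_n\ge\int_{-\eps_j}^{\eps_j}\sum_{U_j=s}|\partial_nU_j|\,ds.
\]
Each of the two free boundaries has area element at most $\sqrt2$. Therefore
\[
(8-o(1))\,\eps_j\int_{Q_1'}\zeta\le2\iint|\nabla U_j|^2\zeta\le4\sqrt2\,\eps_j\int_{Q_1'}\zeta+C\eps_j^2,
\]
which is false for large $j$.

\medskip
\noindent\textit{Step 3. Conclusion.}
In both cases, $w_j^\pm$ converge locally uniformly to one function $w$. It extends to a caloric function for $(x',t)\in Q_1'$ and $|\sigma|<1$, even in $\sigma$ and bounded by $1$. With $q=\nabla'w(0)$, we have $|q|\le C(n)$ and
\[
|w-w(0)-q\cdot x'|\le C(n)\theta^2\le\theta/4\quad\text{for }(x',t)\in Q'_\theta,\ |\sigma|\le\theta,
\]
once $\theta(n)$ is small. Let $\tilde\ell_j=\ell_j+h_j(w(0)+q\cdot x'+\beta_j(q)\sigma)$. This function is planar, and since $\beta_j(q)\to0$, it satisfies the conclusion for large $j$. This is a contradiction.
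\end{proof}

Define $\alpha\in(0,1)$ by $\theta^\alpha=\frac12$, and write $d=\eps-|s|$.

\begin{lemma}[$C^{1+\alpha}$ estimate]\label{lem:C1a}
Let $\delta\le\delta_0(n,\lambda)$. Then over $Q'_{2/3}$ we have $z^+=z^-=:z$ and $\|z\|_{C^{1+\alpha}}\le C\delta$. The function $z$ solves \eqref{eq:hod} for $|s|<\eps$ and \eqref{eq:bc} on the faces. Moreover,
\begin{equation}\label{eq:weighted}
|\nabla^k\partial_t^mz|\le C_{k,m}\,\delta\,d^{1+\alpha-k-2m}\quad\text{for }k+2m\ge2.
\end{equation}
\end{lemma}

\begin{proof}
Iterate Proposition~\ref{prop:improve}, starting from $r=\frac18$, $h=16\delta$ and $\ell=0$. The slopes stay below $C\delta\le h_0$. For each face point $Z_0$ over $Q'_{3/4}$, we obtain a planar $\ell_{Z_0}$ with $|\nabla\ell_{Z_0}|\le C\delta$ and
\[
|z^\pm-\ell_{Z_0}|\le C\delta r^{1+\alpha}\quad\text{in }S_r(Z_0),\qquad0<r\le\tfrac18.
\]
Let $Z_0,Z_1$ be face points at parabolic distance $r$, possibly on opposite faces. Comparing their expansions in the $x'$ directions gives $|\nabla'\ell_{Z_0}-\nabla'\ell_{Z_1}|\le C\delta r^\alpha$. The same bound holds for $\partial_s\ell=b(\nabla'\ell)$.

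At a point with $d>0$, apply Lemma~\ref{lem:interior} with radius $d/2$ and with $\ell=\ell_{Z_0}$, where $Z_0$ is the nearest face point. This gives $z^+=z^-$, the bounds \eqref{eq:weighted}, and $|\nabla z-\nabla\ell_{Z_0}|\le C\delta d^\alpha$. The H\"older estimate follows from \eqref{eq:weighted} for pairs of points at distance less than $d/8$, and from the expansions for all other pairs.
\end{proof}

\section{Higher-order estimates}\label{sec:higher}

\subsection{Estimates on the thin strip}
Let $\|\cdot\|^*_{k+\alpha;r}$ be the $C^{k+\alpha}$ norm on $S_r(Z)$, computed after rescaling the domain to $r=1$. The next lemma is proved in Appendix~\ref{sec:app}.

\begin{lemma}[Linear estimates]\label{lem:schauder}
The following hold with $C=C(n,\alpha)$, independent of $\eps$ and $r$. If $y\in C^{2+\alpha}(S_{2r})$, $g\in C^{1+\alpha}(S_{2r})$ and $y_s=g$ on the faces, then
\begin{equation}\label{eq:schauder2}
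\|y\|^*_{2+\alpha;r}\le C\Bigl(r^2\|y_t-\Delta y\|^*_{\alpha;2r}+r\|g\|^*_{1+\alpha;2r}+\sup_{S_{2r}}|y|\Bigr).
\end{equation}
If $r\le\eps/10$, $y\in C^{1+\alpha}(S_{2r})$ is smooth off the faces, $g\in C^\alpha(S_{2r})$ and $y_s=g$ on the faces, then, with $d_r=\min\{d,r\}$,
\begin{equation}\label{eq:schauder1}
\|y\|^*_{1+\alpha;r}\le C\Bigl(r^{1+\alpha}\sup_{S_{2r}}d_r^{1-\alpha}|y_t-\Delta y|+r\|g\|^*_{\alpha;2r}+\sup_{S_{2r}}|y|\Bigr).
\end{equation}
\end{lemma}

We combine it with the usual absorption argument. Suppose that $y\in C^{k+\alpha}$ over $\overline{Q'_R}$, where $k\in\{1,2\}$, and that
\begin{equation}\label{eq:absorb}
\|y\|^*_{k+\alpha;r}\le C\delta\|y\|^*_{k+\alpha;3r}+M
\end{equation}
whenever $r\le r_1$ and $S_{3r}(Z)$ lies over $Q_R'$. Let $r(Z)$ be one tenth of the smaller of $r_1$ and the parabolic distance from $(x',t)$ to the parabolic boundary of $Q'_R$. Let $M'<\infty$ be the supremum over $Z$ of the norms on $S_{r(Z)}(Z)$. By covering, the norms on $S_{3r(Z)}(Z)$ are at most $CM'$. Hence $M'\le2M$ for small $\delta$. This bounds $\|y\|_{C^{k+\alpha}}$ over $Q'_{R'}$ by $C(n,r_1,R-R')M$ for each $R'<R$.

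\begin{proof}[Proof of Theorem~\ref{thm:flat} in cases \textup{(a)--(c)}]
We work over a decreasing family of cylinders between $Q'_{2/3}$ and $Q'_{1/2}$.

\medskip
\noindent\textit{Step 1. Smoothness for fixed $\eps$.}
This step is needed only for viscosity solutions. Let $y$ be a difference quotient of $z$ in an $x'$ direction. Then $y\in C^{1+\alpha}$, $|y|\le C\delta$, and
\[
y_t-\Delta y=(a(\nabla z)-I):D^2y+c_1\cdot\nabla y,\qquad y_s=c_2\cdot\nabla'y\ \text{ on the faces}.
\]
By Lemma~\ref{lem:C1a}, $a(\nabla z)-I$ and $c_2$ are $O(\delta)$ in $C^\alpha$. Also $|c_1|\le C\delta d^{\alpha-1}$, with the corresponding bounds on its derivatives. The interior Schauder estimate, applied to $y$ minus its tangent affine function, gives
\[
r^{1+\alpha}d_r^{1-\alpha}|D^2y|\le C\|y\|^*_{1+\alpha;3r}\quad\text{in }S_{2r}.
\]
So \eqref{eq:schauder1} yields \eqref{eq:absorb} with $k=1$, $r_1=\eps/10$ and $M=C\delta$. Letting the increment tend to zero, we find $\nabla'z\in C^{1+\alpha}$.

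Now \eqref{eq:hod}--\eqref{eq:bc} is a linear Neumann problem for $z$ with $C^\alpha$ coefficients and $C^{1+\alpha}$ data. Classical Schauder theory \cite[Chapters IV and V]{Lie} gives $z\in C^{2+\alpha}$, and further difference quotients give $z\in C^\infty$ up to the faces. Thus $u$ is classical.

\medskip
\noindent\textit{Step 2. The uniform $C^{2+\alpha}$ estimate.}
Since $a(0)=I$, $b(0)=0$, $Db(0)=0$ and $\|\nabla z\|_{C^\alpha}\le C\delta$, we have
\[
r^2\|(a(\nabla z)-I):D^2z\|^*_{\alpha;2r}+r\|b(\nabla'z)\|^*_{1+\alpha;2r}\le C\delta\|z\|^*_{2+\alpha;2r}.
\]
So \eqref{eq:schauder2} gives \eqref{eq:absorb} for $z$, with $k=2$, $r_1=1$ and $M=C\delta$. Hence $\|z\|_{C^{2+\alpha}}\le C\delta$.

\medskip
\noindent\textit{Step 3. Higher derivatives.}
Let $y$ be obtained from $z$ by $l\ge1$ differentiations in the variables $(x',t)$. Assume that the derivatives obtained by fewer such differentiations are $O(\delta)$ in $C^{2+\alpha}$. Then
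\begin{align*}
y_t-\Delta y&=(a(\nabla z)-I):D^2y+(Da(\nabla z)\nabla y):D^2z+f,\\
y_s&=Db(\nabla'z)\cdot\nabla'y+g\quad\text{on the faces},
\end{align*}
where $\|f\|_{C^\alpha}+\|g\|_{C^{1+\alpha}}+\sup|y|\le C_l\delta$. By Step 2 and \eqref{eq:schauder2}, we obtain \eqref{eq:absorb} with $M=C_l\delta$ and with $C$ independent of $l$. Thus $\|y\|_{C^{2+\alpha}}\le C_l\delta$.

This bounds all derivatives of $z$ that contain at most two differentiations in $s$. The others are bounded inductively by solving \eqref{eq:hod} for $z_{ss}$. Finally, \eqref{eq:main} follows by differentiating $U-x_n=-z(x',U,t)$.
\end{proof}

\subsection{The law of motion}

\begin{lemma}\label{lem:law}
In cases \textup{(a)--(c)} of Theorem~\ref{thm:flat}, \eqref{eq:reg} and \eqref{eq:law} hold in $\mathcal I_{1/2}$ with $\eta=1$ and with constants depending also on $\lambda$.
\end{lemma}

\begin{proof}
Let $\phi=-\log|\nabla U|$. We use the following identities of \cite[Sections 2 and 3]{AT}, valid for any caloric function without critical points:
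\begin{equation}\label{eq:ATid}
v+H=\partial_\nu\phi,\qquad(\partial_t-\Delta)\phi=|\mathbf A|^2-(\partial_\nu\phi)^2,\qquad\partial_\nu\nu=-\nabla_T\phi,
\end{equation}
where $\nabla_T=(I-\nu\otimes\nu)\nabla$. As a function of $(x',s,t)$, $\phi$ has uniformly bounded derivatives and vanishes on both faces. Hence $\phi=(\eps^2-U^2)\psi$, where $-\psi$ is the second divided difference of $\phi$ at $-\eps,s,\eps$. This is an average of $\frac12\phi_{ss}$, so all derivatives of $\psi$ are uniformly bounded. In particular $\phi=O(\eps^2)$, which completes \eqref{eq:reg}.

Substituting into the second identity of \eqref{eq:ATid} gives
\begin{equation}\label{eq:psi}
2\psi+4U\partial_\nu\psi=|\mathbf A|^2+\mathcal R,\qquad\mathcal R=O(\eps^2),\quad\nabla\mathcal R=O(\eps).
\end{equation}
The vector $\partial_\nu\nu=-(\eps^2-U^2)\nabla_T\psi$ is $O(\eps^2)$, and its gradient is $O(\eps)$. Since $\mathbf B=\mathbf A+\partial_\nu\nu\otimes\nu$ and $\partial_\nu\mathbf B=\nabla(\partial_\nu\nu)-\mathbf B^2$, we get $\partial_\nu|\mathbf A|^2=-2\operatorname{tr}\mathbf A^3+O(\eps)$. Differentiating \eqref{eq:psi} now gives $\partial_\nu\psi=-\frac13\operatorname{tr}\mathbf A^3+O(\eps)$. Finally, by \eqref{eq:psi} again,
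\begin{align*}
v+H&=-2U|\nabla U|\psi+(\eps^2-U^2)\partial_\nu\psi\\
&=-U|\mathbf A|^2+(\eps^2+3U^2)\partial_\nu\psi+O(\eps^3).
\end{align*}
This proves \eqref{eq:law}.
\end{proof}

\section{The discrepancy estimate and monotonicity}\label{sec:mono}

From now on all solutions are classical.

\subsection{The discrepancy estimate}

\begin{lemma}\label{lem:modica}
Let $u$ be a solution in $Q_R$. Then in $Q_{R/2}$,
\[
|\nabla U|^2\le1+C(n)\frac{\eps^2-U^2}{R^2}\ \text{ in }\Omega,\qquad\pm(v+H)\le C(n)\frac\eps{R^2}\ \text{ on }\Gamma^\pm.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a standard cutoff, equal to $1$ on $Q_{R/2}$ and vanishing near the parabolic boundary of $Q_R$. The function $F=\zeta^2(|\nabla U|^2-1)-K(\eps^2-U^2)$ vanishes on $\Gamma$ and is non-positive where $\zeta=0$. At a positive maximum we would have $|\nabla U|>1$ and
\begin{align*}
0\le(\partial_t-\Delta)F&\le-2\zeta^2|D^2U|^2+8\zeta|\nabla\zeta||D^2U||\nabla U|+(CR^{-2}-2K)|\nabla U|^2\\
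&\le(C'R^{-2}-2K)|\nabla U|^2.
\end{align*}
This is impossible for $K=C'R^{-2}$, which proves the first estimate. That estimate is an equality on $\Gamma$. The second follows by comparing outer normal derivatives, since $\partial_\nu|\nabla U|^2=-2(v+H)$ on $\Gamma$.
\end{proof}

\subsection{The monotonicity formula}
The following computation is Ilmanen's \cite{Ilm}, adapted to \eqref{eq:FBAC}. Let $u$ be a solution in $Q_R$, with $\eps\le R$. Let $\zeta(x)$ be a standard cutoff, equal to $1$ on $B_{R/4}$ and supported in $B_{R/2}$. For $y\in B_{R/8}$ and $\tau\le R^2$, write $\rho=\rho_{\sqrt{\tau-t}}(x-y)$ and set
\begin{gather*}
\mathcal G_{y,\tau}(t)=\int\zeta^2\rho\,d\mu_t,\qquad\Lambda=R^{-n-1}\int_{-R^2}^0\mu_t(B_R)\,dt,\\
\mathcal D_{y,\tau}(t)=\frac1{8\eps}\int_{\Omega_t\cap B_{R/4}}\rho\left[\Bigl(2U_t-\frac{(x-y)\cdot\nabla U}{\tau-t}\Bigr)^2+\frac{(1-|\nabla U|^2)_+}{\tau-t}\right]dx.
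\end{gather*}

\begin{lemma}[Monotonicity]\label{lem:mono}
If $-R^2/4<t_1<t_2\le\min\{0,\tau-\eps^2\}$, then
\[
\mathcal G_{y,\tau}(t_2)+\int_{t_1}^{t_2}\mathcal D_{y,\tau}\,dt\le\Bigl(1+\frac{C\eps}R\Bigr)\Bigl(\mathcal G_{y,\tau}(t_1)+C\Lambda\frac{\tau-t_1}{R^2}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\varphi=\zeta^2\rho$. Combining \eqref{eq:dissip} with \eqref{eq:stress} for $\xi=\nabla\varphi$, we find that $\frac d{dt}\int_{\Omega_t}\varphi e$ equals
\[
\int_{\Omega_t}e(\varphi_t+\Delta\varphi)-2\varphi(U_t+\nabla\log\varphi\cdot\nabla U)^2-2\varphi\,D^2\log\varphi\,(\nabla U,\nabla U).
\]
We have $\rho_t+\Delta\rho=-\frac\rho{2(\tau-t)}$ and $D^2\log\rho=-\frac I{2(\tau-t)}$. On the support of $\nabla\zeta$, we have $\rho+R|\nabla\rho|\le C(\tau-t)R^{-n-1}$ and $|\zeta^2D^2\log\zeta|\le CR^{-2}$. Lemma~\ref{lem:modica} therefore gives
\[
\mathcal G'+\mathcal D\le\frac{C\eps^2}{R^2(\tau-t)}\,\mathcal G+C\frac{\tau-t}{R^{n+3}}\,\mu_t(B_R).
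\]
The Gronwall factor is at most $(2R^2/\eps^2)^{C\eps^2/R^2}\le1+C\eps/R$.
\end{proof}

Let $\eps\le r_0\le R/8$. Taking $\tau=t_2+r^2$ and averaging over $t_1$, we obtain
\begin{equation}\label{eq:average}
\Theta(u;Q_{r_0})\le\Bigl(1+\frac{C\eps}R\Bigr)\Bigl(\sup_{|y|<r_0,\ |\tau|\le r_0^2}\frac1{r_0^2}\int_{-3r_0^2}^{-2r_0^2}\mathcal G_{y,\tau}\,dt+C\Lambda\frac{r_0^2}{R^2}\Bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:flat} in case \textup{(d)}]
Consider solutions satisfying \eqref{eq:flat} and (d), with $\eps_j\le\delta_j\to0$. We drop the index $j$ from $U$. By \eqref{eq:dissip}, $\eps_j^{-1}\iint U_t^2$ is bounded on compact subsets of $Q_1$. For a cutoff $\zeta\ge0$, \eqref{eq:stress} with $\xi=\zeta x_ne_n$ gives
\[
\frac1{\eps_j}\iint_\Omega\zeta\bigl(1-(\partial_nU)^2+|\nabla'U|^2\bigr)\le C\delta_j.
\]
By Lemma~\ref{lem:modica}, it follows that $\eps_j^{-1}\iint\zeta|\nabla'U|^2\to0$. Now \eqref{eq:stress} with $\xi=\zeta e_i$, $i<n$, shows that $\iint\partial_i\zeta\,d\mu^j_t\,dt\to0$. Every weak limit of $\mu_t^j\,dt$ is therefore of the form $\vartheta(t)\,\Hn\llcorner\{x_n=0\}\,dt$, with $\vartheta\le3-\lambda$.

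Apply \eqref{eq:average} with $R=\frac14$, centered at $((x',0),t)$ for $(x',t)\in Q'_{1/2}$. Since $\Lambda\le C(n)$, we can fix $r_0(n,\lambda)$ so that the last term is at most $\lambda/4$. The Gaussians in the supremum form an equicontinuous family, and each has integral at most $1$ over $\{x_n=0\}$. Hence $\Theta\le3-\lambda/2$ in all these cylinders of radius $r_0$, for large $j$.

The sequence was arbitrary, so the same bound holds whenever $\delta\le\delta_0(n,\lambda)$. We conclude by applying case (a) in each of these cylinders.
\end{proof}

\subsection{A lower bound for the volume}

\begin{lemma}\label{lem:clearing}
If $u$ is a solution in $Q_\eps$ and $(0,0)\in\Sigma$, then $|\Omega\cap Q_\eps|\ge c(n)\eps^{n+2}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:modica}, $|\nabla U|\le C$ in $Q_{\eps/2}$. Let $m=m(r)=r^{-n-2}|\Omega\cap Q_r|$, where $r\le\eps/2$, and suppose that $m$ is small. By \eqref{eq:dissip} with a squared cutoff,
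\[
|\Omega_t\cap B_{r/2}|\le Cr^nm\quad\text{for }-r^2/4<t\le0.
\]
So every point of $B_{r/4}$ is within distance $Crm^{1/n}$ of the complement of $\Omega_t$. Hence $\eps^2-U^2\le C\eps rm^{1/n}\chi_\Omega$ in $Q_{r/4}$. Testing \eqref{eq:flux} with a cutoff gives
\[
\int_{-r^2/64}^0\Hn(\Gamma_t\cap B_{r/8})\,dt\le Cr^{n+1}\bigl(r/\eps+m^{1/n}\bigr)m.
\]
Since $\Omega_t$ fills at most half of $B_{r/8}$, the relative isoperimetric inequality gives $|\Omega_t\cap B_{r/8}|\le Cr\Hn(\Gamma_t\cap B_{r/8})$. Thus
\[
m(r/8)\le C\bigl(r/\eps+m(r)^{1/n}\bigr)m(r).
\]
If $r/\eps$ and $m(r)$ were both below a small dimensional constant, then $m(8^{-k}r)\to0$. This is impossible, because $\Omega$ has positive density at each point of $\Sigma$.
\end{proof}

\section{Regularity from curvature or density}\label{sec:proofs}

\subsection{Bounded curvature of the free boundary}

\begin{proof}[Proof of Theorem~\ref{thm:curv}]
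Let $\kappa=\kappa(n)$ be small and $\delta_1=\kappa^2$. Since $\eps\le1$, Lemma~\ref{lem:modica} shows that in $Q_{3/4}$ we have $|\nabla U|\le C$, and that the outward velocity $\pm v$ of $\Omega_t$ on $\Gamma^\pm$ is at most $C\eta$. Rescale by $\kappa/\eta$ around a point of $\mathcal I_{1/2}$. Then in $Q_{100}$, the curvature of $\Gamma_t$ is at most $\kappa$, the outward velocity is at most $C\kappa$, and $\Omega_t$ contains no ball of radius $\kappa$.

\medskip
\noindent\textit{Step 1. The sheet at time $0$.}
Each component of $\Gamma_0\cap B_{10}$ that meets $B_4$ is a graph over a hyperplane, with $C^2$ norm at most $C\kappa$. Distinct components are disjoint. So if two of them come within distance $C\kappa$ in $B_4$, their hyperplanes make an angle at most $C\kappa$.

Take the largest ball in $\Omega_0$ centered at $0$. Keeping it tangent to $\Gamma_0$ at a contact point, enlarge it to a maximal ball $B\subset\Omega_0$. Its radius is at most $\kappa$. By the curvature bound, $B$ touches $\Gamma_0$ at a second point, which lies on a different component. After a rotation, these two components are graphs $f^-<f^+$ over $\overline{B_3'}$, with $C^2$ norms at most $C\kappa$ and with $B$ between them. A third component with a point between them would be a graph between them over all of $\overline{B'_3}$, and would meet $B$. Hence the region between the graphs lies in $\Omega_0$.

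\medskip
\noindent\textit{Step 2. Continuation backward in time.}
Let $T\le4$ be maximal such that the graphs continue smoothly to $\overline{B_3'}\times(-T,0]$ within $\Gamma$, bound a region of $\Omega$, and satisfy $|f^\pm|+|\nabla'f^\pm|\le1$. On this set, the three properties listed at the start of the proof give
\[
|D^2f^\pm|\le C\kappa,\qquad\pm\partial_tf^\pm\le C\kappa,\qquad f^+-f^-\le C\kappa.
\]
Integrating the second inequality from $t$ to $0$ yields $f^+\ge-C\kappa$ and $f^-\le C\kappa$. The third then gives $|f^\pm|\le C\kappa$, and interpolation gives $|\nabla'f^\pm|\le C\kappa$. Since $\Omega$ lies locally on one side of the smooth hypersurface $\Gamma$, the implicit function theorem shows that $T=4$.

\medskip
\noindent\textit{Step 3. Conclusion.}
Let $\tilde u$ equal $u$ between the graphs, and extend it above and below by its boundary values. This is a classical solution in $Q_2$, and $\tilde U$ varies by at most $C\kappa$ on each vertical line. Suppose that both boundary values are the same, say $1$. Then $(\Delta-\partial_t)(\eps-\tilde U)$ is the area measure of the two graphs, and testing with a cutoff gives $c(n)\le C\kappa$. This is false for small $\kappa$.

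So the boundary values differ, and the rescaled parameter is at most $C\kappa$. In the original variables this reads $\eps\eta\le C\kappa^2\le1$. After reflecting $x_n$ if necessary, $\tilde u$ satisfies \eqref{eq:flat} and (c) with $\delta=C\kappa$. We apply Lemma~\ref{lem:law} at the origin and scale back.
\end{proof}

\subsection{Density close to one}

\begin{proof}[Proof of Theorem~\ref{thm:brakke}]
Rescale by $\sqrt{\delta_2}$ around a point of $\mathcal I_{1/2}$. By Theorem~\ref{thm:flat}(a) and Lemma~\ref{lem:law}, it is enough to show that for small $\delta_2$ the rescaled solution satisfies \eqref{eq:flat} with $\delta=\delta_0(n,\frac12)$, after an orthogonal change of coordinates.

Suppose not. Then there are solutions $u_j$ in $Q_{R_j}$ for which this fails, with
\[
R_j\to\infty,\qquad\eps_j\to0,\qquad\Theta(u_j;Q_{R_j})\le1+o(1),\qquad(0,0)\in\Sigma_j.
\]
We may assume that $\Sigma_j$ converges locally to a closed set $\Sigma_\infty$. We use Lemma~\ref{lem:mono} with $R=R_j$, for which $\Lambda\le C$.

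\medskip
\noindent\textit{Step 1. The density is at least one.}
Let $(y,\tau)\in\Sigma_\infty$. We claim that there are $(y_j,\tau_j)\to(y,\tau)$ and $t_j\to\tau$ with
\begin{equation}\label{eq:lower}
t_j\le\min\{0,\tau_j-\eps_j^2\},\qquad\mathcal G_{y_j,\tau_j}(t_j)\ge1-o(1).
\end{equation}
We drop the index $j$. Choose $(x_0,t_0)\in\Sigma$ converging to $(y,\tau)$, and put $K=|\log\eps|$ and $r=K^{n+3}\eps\to0$. The density bound gives $|\Omega\cap Q_r(x_0,t_0)|\le C\eps r^{n+1}$.

The earlier half of this cylinder contains $c(r/K\eps)^{n+2}$ disjoint cylinders $Q_{3K\eps}(\bar x,\bar t)$. If every $Q_{2K\eps}(\bar x,\bar t)$ met $\Sigma$, then Lemma~\ref{lem:clearing} would give $|\Omega\cap Q_r(x_0,t_0)|\ge cK\eps r^{n+1}$. So one of them misses $\Sigma$.

Consider the closed balls with this center $\bar x$ and radius $K\eps+2(t-\bar t)_+/r$, for $t>\bar t-4K^2\eps^2$. At time $t_0$ the ball contains $x_0$. Hence the balls first meet $\Sigma$ at a point $(x_*,t_*)$ with $\bar t<t_*\le t_0$. Until then $u$ is constant on them, and we may assume that $u=1$ there.

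Rescale by $\sqrt K\eps$ around $(x_*,t_*)$, and rotate $\bar x-x_*$ to the direction $e_n$. The balls now have radius at least $\sqrt K$ and speed at most $2\sqrt K\eps/r\to0$. So Corollary~\ref{cor:one} applies. Letting the Gaussian scale in \eqref{eq:count} tend to zero slowly, choosing a suitable time and scaling back, we get \eqref{eq:lower} with $y_j=x_*$.

\medskip
\noindent\textit{Step 2. The limit lies in a static hyperplane.}
Take points $(y^k,\tau^k)\in\Sigma_\infty$ for $k=0,\dots,n$, with $(y^0,\tau^0)=(0,0)$. Fix $T>1+\max_k|\tau^k|$. For the centers given by Step 1, Lemma~\ref{lem:mono} and the density bound imply
\[
\int_{-2T}^{-T}\mathcal D_{y_j^k,\tau_j^k}\,dt\to0,\qquad\mathcal G_{y_j^0,\tau_j^0}\to1\ \text{ uniformly on }[-2T,-T].
\]
The density bound at twice the scale controls the Gaussian tails. Hence, for some $N=N(n)$, we have $\mu_t^j(B_{N\sqrt T})\ge cT^{(n-1)/2}$ for these $t$. Let $E=B_{N\sqrt T}\times[-2T,-T]$. The second term of $\mathcal D$ shows that $\eps_j^{-1}\iint_E|\nabla U_j|^2$ stays bounded away from zero.

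We compare this with the sum over $k$ of the first terms of $\mathcal D$. We find points $(x,t)\in E\cap\Omega_j$ at which $\nabla U_j\ne0$ and
\[
2(\tau_j^k-t)\,v+(x-y_j^k)\cdot\nu=o(1)\quad\text{for all }k.
\]
The relation for $k=0$ gives $|v|\le N/\sqrt T+o(1)$. Subtracting it from the others, we get $|y^k\cdot\nu|\le2N|\tau^k|/\sqrt T+o(1)$. Letting $j\to\infty$ and then $T\to\infty$, we obtain a unit vector orthogonal to $y^1,\dots,y^n$. These points were arbitrary, so the spatial projection of $\Sigma_\infty$ does not span $\R^n$. After a rotation, $\Sigma_\infty\subset\{x_n=0\}$.

\medskip
\noindent\textit{Step 3. The two phases differ.}
In $Q_2$, $u_j$ is identically $1$ or $-1$ on each side of a slab $\{|x_n|\le o(1)\}$. If the two values agreed along a subsequence, Corollary~\ref{cor:one} with $L=2$ would contradict the density bound. So they differ, and \eqref{eq:flat} holds for large $j$ after reflecting $x_n$ if necessary. This contradiction completes the proof.
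\end{proof}

\appendix
\section{Linear estimates on a thin strip}\label{sec:app}

Let $g^{(\varrho)}$ be the mollification of $g$ in $(x',t)$ at parabolic scale $\varrho$, with a kernel that is even in $x'$ and uses only earlier times. For a function $g$ on a face, let $\mathcal E g=d\,g^{(d)}$. This standard extension maps $C^{k+\alpha}$ to $C^{k+1+\alpha}$ for $k=0,1$, and $\partial_d\mathcal Eg=g$ on the face. It also satisfies $|D^2\mathcal Eg|+|\partial_t\mathcal Eg|\le C\|g\|_{C^\alpha}d^{\alpha-1}$.

\begin{proof}[Proof of Lemma~\ref{lem:schauder}]
We rescale to $r=1$.

\medskip
\noindent\textit{Step 1. Proof of \eqref{eq:schauder2}.}
If $\eps\ge\frac1{100}$, this is the classical local Schauder estimate for the Neumann problem \cite[Chapter IV]{Lie}. Let $\eps<\frac1{100}$ and $\|g\|_{C^{1+\alpha}}\le1$. We construct a function over $Q'_{3/2}$ that is bounded in $C^{2+\alpha}$ and whose $s$-derivative equals $g$ on both faces.

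Set $y_1=\int_0^sg^{(\eps)}\,ds'$. Then $\partial_sy_1=g^{(\eps)}$ is bounded in $C^{1+\alpha}$. If $T$ is $\partial_t$ or a second derivative in $x'$, the estimates for mollifiers give
\[
|Ty_1|\le C\eps^\alpha,\qquad|\nabla Ty_1|\le C\eps^{\alpha-1},\qquad|\partial_tTy_1|\le C\eps^{\alpha-2}.
\]
So $Ty_1$ is bounded in $C^\alpha$. Over a time interval of length $\tau$, $\nabla'y_1$ changes by at most $C\eps\min\{\tau^{\alpha/2},\tau\eps^{\alpha-2}\}\le C\tau^{(1+\alpha)/2}$. Hence $\|y_1\|_{C^{2+\alpha}}\le C$.

The remainder $g_1=g-g^{(\eps)}$ is bounded in $C^{1+\alpha}$, with $|g_1|\le C\eps^{1+\alpha}$ and $|\nabla'g_1|\le C\eps^\alpha$. Rescale the strip to width $2$. Then $\eps^{-1-\alpha}g_1$ is bounded in $C^{1+\alpha}$ on each face. Apply $\pm\mathcal E$ at each face, cut off at distance $\frac12$, scale back, and multiply by $\eps^{2+\alpha}$. This gives $y_2$ with $\partial_sy_2=g_1$ on the faces and $\|y_2\|_{C^{2+\alpha}}\le C$.

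Now $y-y_1-y_2$ has zero Neumann data. Extend it to all $s\in\R$ by repeated even reflection. This does not increase the $C^\alpha$ norm of its image under $\partial_t-\Delta$. The interior Schauder estimate for the heat equation then gives \eqref{eq:schauder2}.

\medskip
\noindent\textit{Step 2. Proof of \eqref{eq:schauder1}.}
We use the following interior estimate \cite[Theorem 4.8]{Lie}, as in \cite{AT}: if $\iint_{Q_\varrho}|y_t-\Delta y|\le M\varrho^{n+1+\alpha}$ on all subcylinders $Q_\varrho$ of a cylinder, then the $C^{1+\alpha}$ norm of $y$ on a smaller cylinder is at most $C(M+\sup|y|)$.

The set $S_2$ meets at most one face. If it meets one, subtract $\pm\mathcal Eg$ to remove the Neumann data, and reflect evenly. In either case, the image of the resulting function under $\partial_t-\Delta$ is bounded by $\min\{d,1\}^{\alpha-1}$ times the right-hand side of \eqref{eq:schauder1}. The integral of this weight over any $Q_\varrho$ is at most $C\varrho^{n+1+\alpha}$, so the quoted estimate applies.
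\end{proof}

\end{document}
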